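# Characterization of the directed landscape by Gaussian integration by parts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Stein lemma for the directed landscape. Consider continuous planar directed metrics that satisfy metric composition, have independent stationary increments, are ergodic in space, and obey polynomial moment bounds. One Gaussian integration by parts identity singles out the directed landscape among them, up to an affine change of coordinates. The identity involves a single solution started from Brownian motion. We assume no KPZ distribution, no scaling exponent, no limit shape and no independence in space.

## 1. Introduction

The Kardar–Parisi–Zhang (KPZ) universality class has two central limit objects. The KPZ fixed point [MQR] describes growing interfaces, and the directed landscape [DOV] describes random metrics. Both were constructed from solvable models, and both are expected to govern many models that have no formulas. Proving this calls for descriptions of the limits that can be checked without formulas.

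**Characterizing the limit objects.** Dauvergne and Zhang [DZ] showed that the landscape is determined by independence in time, the triangle inequality and its KPZ fixed point marginals. They need no independence in space, but they take the fixed point as input. Aggarwal and Huang [AH] characterized the Airy line ensemble by its Gibbs property and its parabolic shape. Gräfner, Gubinelli and Perkowski [GGP] characterized the stationary fixed point among weak solutions of the inviscid Burgers equation. According to [KSZ], preliminary preprints of Armstrong and of Bou-Rabee, Yang and Zhang report landscape convergence for certain first and last passage models. We have not seen those preprints and do not use them.

**Integration by parts.** The normal law is characterized by the identity $\mathbb E[X\xi(X)]=\mathbb E\xi'(X)$. Identities of this kind are known in the KPZ class. They give the two-point function [Pim], the invariance of white noise [GQ], and formulas relating covariance to coalescence [GQX, Zha]. We prove a converse: one such identity determines the whole landscape.

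### 1.1 Main result: the characterization theorem

Write $\mathbb R^4_\uparrow=\{(y,s;x,t):s<t\}$, $\mathcal M_{s,t}(y,x)=\mathcal M(y,s;x,t)$ and $\iota(x)=x$. The symbol $\diamond$ denotes metric composition, so $f\diamond K(x)=\sup_y f(y)+K(y,x)$ and $f\diamond g=\sup(f+g)$. Brownian motions are two-sided, vanish at $0$ and have diffusivity $2$.

**Definition 1.1.** A *flow* is a random continuous function $\mathcal M:\mathbb R^4_\uparrow\to\mathbb R$ with the following properties.

1. (Composition and planarity) Almost surely $\mathcal M_{s,t}=\mathcal M_{s,r}\diamond\mathcal M_{r,t}$ for $s<r<t$. Also, for $y\le y'$ and $x\le x'$,
$$\mathcal M_{s,t}(y,x)+\mathcal M_{s,t}(y',x')\ge\mathcal M_{s,t}(y,x')+\mathcal M_{s,t}(y',x).$$
2. (Increments) Increments over disjoint time intervals are independent. The law of $\mathcal M_{s,t}$ depends only on $t-s$, and is invariant and ergodic under the shifts $(y,x)\mapsto(y+z,x+z)$.
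3. (Moments) For all $t>0$ and $k\ge1$, the variable $\sup_{|x|,|y|\le k}|\mathcal M_{0,t}(y,x)|$ is in $L^k$. The $L^k$ norm of $\sup_{|x|\le1,\,y\in\mathbb R}(\mathcal M_{0,t}(y,x)+a|y|)$ is at most polynomial in $a\ge1$.

Let $B$ be a Brownian motion independent of $\mathcal M$. For $a\in\mathbb R$ and $t>0$ put
$$h_0=B+a\iota,\qquad h_t=h_0\diamond\mathcal M_{0,t}.$$
Let $Y_x$ be the leftmost maximizer in the definition of $h_t(x)$. It is the starting point of a geodesic to $(x,t)$, and planarity makes it nondecreasing in $x$.

A *test variable* has the form
$$\Xi=\xi\big(h_0(y_1),\dots,h_0(y_m);\,h_t(x_1),\dots,h_t(x_n)\big).$$
Here $\xi$ is smooth, bounded with bounded derivatives, and unchanged when one constant is added to all its arguments. Let $D^0_y\Xi$ be the sum of the partial derivatives in the arguments $h_0(y_i)$ with $y_i>y$. Define $D^t_x\Xi$ in the same way for $h_t$. These are the responses of $\Xi$ to an infinitesimal step in the profile.

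We say that $\mathcal M$ satisfies the *Stein identity* if, for all $a$, $t$, $\Xi$ and $\psi\in C_c^\infty(\mathbb R)$,
$$\mathbb E\Big[\Xi\int\psi\,d(h_t-a\iota)\Big]=2\,\mathbb E\int\psi(x)\big(D^t_x\Xi+D^0_{Y_x}\Xi\big)\,dx.\tag{S}$$
Thus a step in the final profile is accompanied by a step in the initial profile, placed at the start of the geodesic.

**Theorem 1.2.** *A flow $\mathcal M$ satisfies* (S) *if and only if there are constants $b,c\in\mathbb R$, $\tau>0$ and a directed landscape $\mathcal L$ such that*
$$\mathcal M(y,s;x,t)=\mathcal L(y+cs,\tau s;\,x+ct,\tau t)+b(t-s).$$

**Remark 1.3.**

1. The hypotheses contain no scaling relation and no curvature condition. The parabola, the exponents $1/3$ and $2/3$, and the Tracy–Widom law are all conclusions.
2. We do not assume that distant parts of space are independent. Ergodicity cannot be dropped, since adding $W_t-W_s$ for an independent Brownian motion $W$ preserves every other hypothesis.
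3. The identity refers to one solution at a time. It says nothing directly about how different initial conditions are coupled.
4. Section 5 shows that (S) also holds for the O'Connell–Yor polymer. So it is (S) together with metric composition that selects the landscape.

### 1.2 Structure of the paper and proof overview

Section 2 collects what we use about the landscape. Section 3 proves the characterization, apart from one estimate that is proved in Section 4. Section 5 verifies (S) for the landscape, which gives the converse and is also an input to Section 3.

The identity first gives a weak localization bound for geodesics. This makes the second differences of the growth rate log-convex in the slope, which forces a parabolic limit shape. The bound then improves to the KPZ exponents.

Next we run a profile $h_t$ forward through $\mathcal M$ and an independent profile $g_t$ backward through $\mathcal L$. The aim is to show that $\mathbb E[h_t\diamond g_t]$ is constant in $t$. We replace the maximum by a soft maximum at inverse temperature $\beta$, with Gibbs density $\pi$. The time derivative is then formally
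$$\tfrac14\,\mathbb E\int\pi\,(h'+g')(h'-g').$$
The density $\pi$ depends only on $h+g$. Integrating by parts in $h-g$ therefore leaves $\beta^{-1}$ times the integral of $\pi$ against the shock measures of the two profiles.

A direct bound on this term has order one. We gain a power of $\beta$ by showing that the maximizer of $h+g$ cannot be located from $h$ alone on a set as thin as the shocks.

**Related ideas.** Interpolating in time between $\mathcal M$ and $\mathcal L$ is the exchange strategy of [DZ], and our last step uses their theorem. The exit point argument follows [CG, BCS]. The soft maximum plays the role of the doubling of variables in [CL]. Our replacement step is a form of the second-order Boltzmann–Gibbs principle [GJ].

The closest work is [GGP], together with the research drafts of Gubinelli credited there. Local Gaussian projection and change of slope appear in that work, and our shock term corresponds to its viscosity defect. There the defect is removed by a correlation inequality, under a one-sided monotonicity condition on time-reversed observables. We assume no such condition, and we do not assume the Burgers equation.

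**What is not proved.** The larger goal is convergence to the landscape, at fixed coupling, for growth models that have neither a variational formula nor a known invariant measure. This paper falls short of that goal and proves convergence for no new microscopic model. For a model driven by smooth Gaussian noise, the computation in Section 5 formally gives (S) with a random kernel in place of the sign function. We have not been able to show that this kernel becomes deterministic at large scales.

## 2. Preliminaries

We write $\|\cdot\|_k$ for the $L^k$ norm of a random variable. Constants $C,c>0$ may change from line to line.

### 2.1 The directed landscape

The landscape $\mathcal L$ is a flow. Composition, planarity and the shape bounds are in [DOV], and spatial mixing is in [HP]. Its law is invariant under time reversal, shears and $1{:}2{:}3$ scaling [DOV, Lemma 10.2]. It also preserves Brownian motion modulo constants [MQR]. It follows that
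$$\mathbb E\,(B+a\iota)\diamond\mathcal L_{0,t}(x)=ax+a^2t/4.\tag{2.1}$$
Indeed, for $a=0$ the mean is both additive in $t$ and proportional to $t^{1/3}$, so it vanishes. Shear invariance gives the general case.

We use two further results.

**Theorem 2.1** ([DOV, Theorem 1.5], rescaled to diffusivity $2$). *Let $L_n(y,x)$ be the last passage value from $y$ to $x$ across $n$ independent Brownian motions. There is a coupling in which*
$$L_n(y,x+n^{1/3}/2)-2n^{2/3}-2n^{1/3}(x-y)\to\mathcal L_{0,1}(y,x)$$
*uniformly on compact sets, in $L^1$.*

Let NW be the set of functions that are rational on a nonempty finite subset of $\mathbb Q$ and equal $-\infty$ elsewhere.

**Theorem 2.2** ([DZ, Theorem 1.2]). *Let $\mathcal K_{s,t}$, for rational $s\le t$, be random operators on* NW *that are independent over disjoint intervals and commute with adding rational constants. Suppose that $\mathcal K_{s,t}f$ has the law of the KPZ fixed point from $f$ at time $t-s$. Suppose also that $g\le\mathcal K_{s,r}f$ implies $\mathcal K_{r,t}g\le\mathcal K_{s,t}f$. Then $\mathcal K_{s,t}f=f\diamond\mathcal L_{s,t}$ for a directed landscape $\mathcal L$.*

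### 2.2 Wiener space

For a functional $\Theta$ of Brownian increments, $D_x\Theta$ is the Malliavin derivative, normalized so that $\mathbb E[\Theta\int\psi\,dB]=2\mathbb E\int\psi D\Theta$.

For fixed $x$, the maximizer $Y_x$ is almost surely unique. To see this, add $\lambda\arctan$ to the initial profile. The maximum is convex in $\lambda$, so it is differentiable at almost every $\lambda$, and differentiability forces uniqueness. The Cameron–Martin theorem transfers this to $\lambda=0$. Hence the derivative of $h_t(x)$ in a direction $\Psi$ of the initial profile is $\Psi(Y_x)$.

We also need the following consequence of Meyer's inequalities [Nua, Section 1.5]. Let $z$ depend on the increments of $B$ in an interval $I$, and have conditional mean zero given the total increment over $I$. Then there is a random function $\mathsf u$ on $I$ such that
$$\mathbb E[\Theta z]=\mathbb E\int_I D_y\Theta\,\mathsf u(y)\,dy,\qquad\int_I\mathsf u=0,\qquad\big\|\|\mathsf u\|_{L^2(I)}\big\|_{k}\le C_k\|z\|_k.\tag{2.2}$$
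Up to a constant, $\mathsf u$ is the gradient of $\mathcal N^{-1}z$, where $\mathcal N$ is the number operator of the bridge on $I$.

## 3. Main characterization: proof of Theorem 1.2

In this section $\mathcal M$ is a flow satisfying (S). We write $h^a_t$ and $Y^a_x$ when the drift matters, and we use the same $B$ for all $a$.

If $\Xi$ depends only on increments of $h_t$, then (S) is the usual Gaussian identity. So $h_t^a-h_t^a(0)$ is a Brownian motion with drift $a$. By composition and independence, $\mathbb Eh^a_t(0)$ is additive in $t$, and we write
$$\mathbb Eh^a_t(0)=t\phi(a).$$
The function $\phi$ is convex. By the moment hypothesis, $|\phi(a)|\le C(1+|a|)^\gamma$ for some $\gamma\ge2$.

### 3.1 Localization

**Lemma 3.1.** *For all $k\ge1$, $t>0$, $\delta\ge1$ and $|a|\le\delta$,*
$$\|h^a_t(0)\|_k+\delta\|Y^a_0\|_k\le C_k(t\delta^\gamma+\delta^{-1}).$$

*Proof.* We may take $k$ even. The field $Z(x)=h_t(x)-h_0(x)-t\phi(a)$ is centered, stationary and ergodic. Apply (S) to $\Xi=\xi(Z(0))$, and subtract the Gaussian integration by parts formula for $B$. This gives
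$$\mathbb E\Big[\Xi\int\psi\,dZ\Big]=2\,\mathbb E\Big[\xi'(Z(0))\Big(\int\psi(x)(\mathbf 1_{x<0}-\mathbf 1_{Y_x<0})\,dx-\int_0^{Y_0}\psi\Big)\Big].$$
By approximation we may take $\psi(x)=(1-x/L)\mathbf 1_{[0,L]}(x)$. Then $\int\psi\,dZ=-Z(0)+L^{-1}\int_0^LZ$, and the last term tends to zero by the ergodic theorem. Therefore
$$\mathbb E[Z(0)\,\xi(Z(0))]=2\,\mathbb E\big[\xi'(Z(0))\big(|\{x>0:Y_x<0\}|+Y_0^+\big)\big].$$
Since $Y_x-x$ has the law of $Y_0$, Minkowski's inequality gives
$$\big\||\{x>0:Y_x<0\}|\big\|_{k/2}\le\int_0^\infty\mathbb P(|Y_0|>x)^{2/k}dx\le2\|Y_0\|_k.$$
Taking $\xi(u)=u^{k-1}$, by truncation, we obtain
$$\|Z(0)\|_k^2\le C_k\|Y_0\|_k.\tag{3.1}$$

Put $F(\delta)=\sup_{|a|\le\delta}\|h^a_t(0)\|_k$. The variational formula gives $h_t^{a\pm\delta}(0)\ge h_t^a(0)\pm\delta Y_0^a$. Hence $\delta\|Y^a_0\|_k\le3F(2\delta)$ for $|a|\le\delta$, and (3.1) yields
$$F(\delta)\le Ct\delta^\gamma+C\sqrt{F(2\delta)/\delta}.$$
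The ratio $\bar F(\delta)=F(\delta)/(t\delta^\gamma+\delta^{-1})$ thus satisfies $\bar F(\delta)\le C+C\sqrt{\bar F(2\delta)}$, with $C$ independent of $t$. If $\bar F(\delta)$ exceeded a large constant, then $\bar F(2^j\delta)$ would grow doubly exponentially in $j$. The moment hypothesis excludes this. ∎

Set $\alpha=1/(1+\gamma)$. For small $r>0$ let $R=r^{9\alpha/5}$. Let $h^R$ equal $h$ on $[-R,R]$ and be constant on each side of this interval. Define
$$w(h)=\mathbb E[h\diamond\mathcal M_{0,r}(0)]-h(0),\qquad w^R(h)=w(h^R).$$
The function $w^R$ is convex and depends only on the increments of $h$ in $[-R,R]$.

**Lemma 3.2.** *For fixed $a$ and $k$, and all small $r$,*
$$\|w^R(B+a\iota)\|_k\le Cr^\alpha,\qquad\|(w-w^R)(B+a\iota)\|_k\le Cr^2.$$

*Proof.* Take $\delta=r^{-\alpha}$ and $h=B+a\iota$. By Lemma 3.1, in every $L^k$ the heights $h_r^a(0)$ and $h_r^{a\pm2\delta}(0)$ are $O(r^\alpha)$, and $Y_0^a$ is $O(r^{2\alpha})$. By Brownian scaling, $|h^R(y)-h(y)|\le\delta|y|+Zr^\alpha$ for all $y$, where $Z$ has bounded moments.

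Let $H=h^R\diamond\mathcal M_{0,r}(0)$, and let $y$ be a maximizer for $H$. Then
$$h_r^a(0)-\delta|Y^a_0|-Zr^\alpha\le H\le\max_\pm h_r^{a\pm2\delta}(0)-\delta|y|+Zr^\alpha.$$
So $H=O(r^\alpha)$ and $y=O(r^{2\alpha})$ in every $L^k$. If both $y$ and $Y_0^a$ lie in $[-R,R]$, then $H=h^a_r(0)$. This fails with probability smaller than every power of $r$. ∎

### 3.2 The limit shape is a parabola

**Lemma 3.3.** *There are $b,c\in\mathbb R$ and $\tau>0$ with $\phi(a)=b+ca+\tau a^2/4$.*

*Proof.* Fix $d>0$ and put $\Delta(a)=\phi(a+d)+\phi(a-d)-2\phi(a)$. By convexity,
$$Q(h):=w^R(h+d\iota)+w^R(h-d\iota)-2w^R(h)\ge0.$$
Lemma 3.2 and the Cameron–Martin formula on $[-R,R]$ give
$$r\Delta(a)+O(r^2)=\mathbb EQ(B+a\iota)=e^{-a^2R/2}\,\mathbb E\big[Q(B)\,e^{a(B(R)-B(-R))/2}\big].$$
The last expectation is log-convex in $a$. Dividing by $r$ and letting $r\to0$ shows that $\Delta$ is log-convex or identically zero. A log-convex function on $\mathbb R$ with polynomial growth is constant.

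Since $d$ was arbitrary, $\phi$ is a polynomial of degree at most two. Finally, $\phi(a)\ge ay+\mathbb E\mathcal M_{0,1}(y,0)$ for every $y$. So $\phi$ is superlinear and $\tau>0$. ∎

The affine change in Theorem 1.2 preserves all the hypotheses. From now on we assume that $\phi(a)=a^2/4$, and we prove that $\mathcal M$ is a directed landscape. We may now take
$$\gamma=2,\qquad\alpha=1/3,\qquad R=r^{3/5}.$$

### 3.3 Perturbed initial data

Let $f$ be smooth, with $f'$ compactly supported. The increments of $B+f$ have density $A=\exp(\frac12\int f'dB-\frac14\int f'^2)$ with respect to Wiener measure. So the increments of $(B+f)\diamond\mathcal M_{0,t}$ have density
$$v=\mathbb E[A\mid h],$$
where $h$ denotes the increments of $h^0_t$. This density has all moments, uniformly in $t$. Let $\chi$ be the identity function truncated to a bounded interval that contains the support of $f'$.

**Lemma 3.4.** *We have $D_xv=\frac12\mathbb E[Af'(Y_x)\mid h]$, where $Y=Y^0$. In particular $|D_xv|\le\frac12\|f'\|_\infty v$. The variation measure $\mathfrak m$ of $x\mapsto D_xv$ satisfies*
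$$\mathfrak m\le C\,\mathbb E[A\,d(\chi\circ Y)\mid h],\qquad\mathfrak m(\mathbb R)\le Cv.$$

*Proof.* Let $\Theta$ be a test variable depending only on $h$. By approximation, (S) applies to $A\Theta$, and $2D^0_yA=f'(y)A$. Therefore
$$\mathbb E\Big[v\,\Theta\int\psi\,dh\Big]=2\,\mathbb E\Big[v\int\psi D\Theta\Big]+\mathbb E\Big[\Theta\,A\int\psi(x)f'(Y_x)\,dx\Big].$$
This identifies the weak derivative of $v$. By Lemma 3.1 it lies in $L^k(\Omega;L^2(\mathbb R))$ for every $k$, so it is the Malliavin derivative [Sug]. The bounds on $\mathfrak m$ follow because $Y$ is monotone. ∎

### 3.4 The exchange

Fix $\beta\ge2$ and $L\ge2$. Put $\eta=\beta^{-10}$ and $V(x)=(|x|-L)_+$. Let $\varrho$ be a fixed smooth even probability density, rescaled to have support in $[-\eta,\eta]$. For a function $X$ define
$$U(X)=\frac1\beta\log\int e^{\beta(\varrho*X-V)},\qquad\pi=e^{\beta(\varrho*X-V-U(X))},\qquad\bar\pi=\varrho*\pi.$$
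Suppose that $X$ is a sum of boundedly many Brownian motions with bounded coefficients, under any coupling. Then
$$\Big\|\sup_{[j,j+1]}\pi\Big\|_k\le C\beta^3e^{-c|j|},\tag{3.2}$$
where $C,c$ depend on $k$ and $L$. Indeed, if $H$ is the Hölder-$2/5$ seminorm of $X$ near $j$, then $\pi\le C(\beta(1+H))^{5/2}$ on $[j,j+1]$. For large $|j|$, the potential $V$ makes $\pi$ exponentially small there, except with exponentially small probability.

The following estimate is proved in Section 4.

**Proposition 3.5.** *There is $c_*>0$ with the following property. Let $t\in(0,1]$, let $h=B\diamond\mathcal M_{0,t}$, and let $g$ be an independent Brownian motion. Construct $\pi$ from $X=h+g$. Then*
$$\mathbb E\int\pi\,d(\chi\circ Y)\le C\beta^{1-c_*},$$
*where $C$ does not depend on $t$ or $\beta$.*

We state the next result at time $1$. Any other time horizon changes only the constants, here and in Proposition 3.5.

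**Proposition 3.6.** *Let $f'$ and $f_2'$ be in $C_c^\infty$, and put $\tilde f(x)=f_2(x)-\sqrt{1+x^2}$. For independent Brownian motions $B,\tilde B$,*
$$\mathbb E\big[(B+f)\diamond\mathcal M_{0,1}\diamond(\tilde B+\tilde f)\big]=\mathbb E\big[(B+f)\diamond\mathcal L_{0,1}\diamond(\tilde B+\tilde f)\big].$$

*Proof.* Choose smooth functions $\tilde f_L$ whose derivatives have compact support and are bounded uniformly in $L$, with
$$\tilde f\le\tilde f_L\le\max(\tilde f,1-L^{3/4}).$$
Take $B,\tilde B,\mathcal M,\mathcal L$ independent. In this proof set
$$h_t=(B+f)\diamond\mathcal M_{0,t},\qquad g_t=\mathcal L_{t,1}\diamond(\tilde B+\tilde f_L),\qquad\Phi(t)=\mathbb EU(h_t+g_t).$$
By Proposition 5.1 and time reversal, everything proved so far applies to $g$ as well.

Take $r=1/n$ and $t\in r\mathbb Z\cap[0,1)$. Write $v$ and $\tilde v$ for the densities of the increments of $h_t$ and $g_{t+r}$. We write expectations involving these two profiles as $\mathbb E[v\tilde v\,\cdot\,]$, with $h,g$ independent Brownian motions and $X=h+g$. In Steps 1 and 2, constants may depend on $\beta$ and $L$. No constant depends on $t$ or $r$.

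**Step 1: Taylor expansion.** We have
$$\Phi(t+r)-\Phi(t)=\mathbb E\big[U(h_{t+r}+g_{t+r})-U(h_t+g_{t+r})\big]-\mathbb E\big[U(h_t+g_t)-U(h_t+g_{t+r})\big].$$
We treat the first term, and the second is symmetric. Put $\Delta=h_{t+r}-h_t$. The linear term in the expansion of $U$ is $\int\bar\pi\Delta$. The remainder is at most
$$\beta\int_0^1\!\!\int\pi^\vartheta(x)\,N_x^2\,dx\,d\vartheta,\qquad N_x=\varrho*\Delta(x)-\varrho*\Delta(0),$$
where $\pi^\vartheta$ is constructed from $h_t+\vartheta\Delta+g_{t+r}$.

Consider first the unperturbed process. Gaussian integration by parts and translation invariance give
$$\mathbb E\Big[\int\psi\,dh^0_r\int\psi\,dB\Big]=2\,\mathbb E\int\psi(x)\psi(x+Y_0)\,dx,$$
with $Y_0$ the maximizer over time $r$. Hence
$$\mathbb E\Big(\int\psi\,d(h^0_r-B)\Big)^2=2\,\mathbb E\int\big(\psi(x+Y_0)-\psi(x)\big)^2dx\le Cr^{4/3}\|\psi'\|_{L^2}^2.$$
So $\|N_x\|_2\le Cr^{2/3}$, uniformly in $x$. Lemma 3.1 also gives $\|N_x\|_k\le Cr^{1/3}$ for every $k$.

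The perturbed law has a density with all moments. By interpolation, Hölder's inequality and (3.2), the expected remainder is $O(r^{5/4})$. Let $\tau_xh=h(x+\cdot)$. The Markov property and Lemma 3.2 now show that the first term equals
$$\mathbb E\Big[v\tilde v\int\bar\pi(x)\,w^R(\tau_xh)\,dx\Big]+O(r^{5/4}).\tag{3.3}$$

**Step 2: replacement by a square.** Let $a_\ell(h)=(h(\ell)-h(-\ell))/2\ell$, which has variance $1/\ell$. For a function $z$ of the increments write
$$[z]=\mathbb E\Big[v\tilde v\int\bar\pi(x)\,z(\tau_xh)\,dx\Big].$$
Suppose that $z$ depends on the increments in $I=[-\ell,\ell]$, where $\ell\le2$, and that $\mathbb E[z\mid a_\ell]=0$. We claim that
$$|[z]|\le C\ell^{7/5}\|z\|_{20}.\tag{3.4}$$

Apply (2.2) to $\Theta=v\tilde v\bar\pi(x)$. Since $\int\mathsf u=0$, only the oscillation of $y\mapsto D_y\Theta$ over $x+I$ contributes. This oscillation is at most $\tilde v\bar\pi(x)(\mathfrak m(x+I)+Cv\ell)$, and $\|\mathsf u\|_{L^1}\le\sqrt{2\ell}\,\|\mathsf u\|_{L^2}$. Moreover,
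$$\mathbb E\int\mathfrak m(x+I)^{10/9}\,dx\le2\ell\,\mathbb E\,\mathfrak m(\mathbb R)^{10/9}\le C\ell.$$
Hölder's inequality on $\mathbb R\times\Omega$, with exponents $10/9$ and $10$, proves (3.4).

Now take $z=w^R-\frac r4(a_R^2-1/R)$, so that $\|z\|_{20}\le Cr^{1/3}$. For $\ell\ge R$ put $z_\ell=\mathbb E[z\mid a_\ell]$. Expand in monic Hermite polynomials:
$$z_R=\sum_nc_nH_n(\sqrt R\,a_R).$$
Then
$$z_\ell=\sum_nc_n(R/\ell)^{n/2}H_n(\sqrt\ell\,a_\ell),\qquad\mathbb Ez(B+a\iota)=\sum_nc_n(a\sqrt R)^n.$$
The last sum is $O(r^2)$ for $a=0,\pm1$, by Lemma 3.2 and $\phi(a)=a^2/4$. Its terms with $n\ge3$ contribute $O(r^{1/3}R^{3/2})=O(r^{6/5})$. Hence $c_nR^{n/2}=O(r^{6/5})$ for $n=0,1,2$. Applying hypercontractivity to the remaining terms, we get for $R\le\ell\le2$
$$\|z_\ell\|_{20}\le Cr^{1/3}(R/\ell)^{3/2}+Cr^{6/5}/\ell.$$

Apply (3.4) to $z-z_R$ and to the differences $z_\ell-z_{2\ell}$, for $\ell=2^jR\le1$. The last function $z_\ell$, which has $\ell\in(1,2]$, is handled by Hölder's inequality. We obtain
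$$|[z]|\le Cr^{1/3}R^{7/5}+Cr^{6/5}\le Cr^{7/6}.$$
Use this in (3.3) and in its counterpart for $g$. The constants $1/R$ cancel, and
$$\Phi(t+r)-\Phi(t)=\frac r4\,\mathbb E\Big[v\tilde v\int\bar\pi(x)\big(a_R(\tau_xh)^2-a_R(\tau_xg)^2\big)dx\Big]+O(r^{7/6}).\tag{3.5}$$

**Step 3: integration by parts in $h-g$.** Put $S(x)=\tilde v\,D_xv-v\,D_x\tilde v$. Let $S_R$ and $X_R$ be the averages of $S$ and $X$ over $[x-R,x+R]$. The difference of squares in (3.5) is $X_R'(x)\,a_R(\tau_x(h-g))$. Both $X_R'$ and $\bar\pi$ are functions of $h+g$. So Gaussian integration by parts in the direction of $h-g$ acts only on $v\tilde v$, and the main term in (3.5) equals
$$\frac r2\,\mathbb E\int\bar\pi\,S_RX_R'=\frac r2\,\mathbb E\int\pi\cdot\varrho*(S_RX_R').$$

For $R\le\eta$, an integration by parts in space gives
$$\big|\varrho*(S_RX'_R)(x)-S(x)(\varrho*X_R)'(x)\big|\le\frac C\eta\,|dS|(I_x)\,\operatorname{osc}_{I_x}X,$$
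where $I_x=[x-2\eta,x+2\eta]$. Multiply by $\pi$, integrate and take expectations. By (3.2) the result is at most $C\beta^3\eta^{2/5}=C/\beta$, with $C$ independent of $\beta$. Replacing $(\varrho*X_R)'$ by $(\varrho*X)'$ costs $o(1)$ as $r\to0$.

Since $\pi'=\beta\pi\,((\varrho*X)'-V')$, we have
$$\int\pi S\,(\varrho*X)'=-\frac1\beta\int\pi\,dS+\int\pi SV'.$$
Here $|dS|\le\tilde v\,\mathfrak m+v\,\tilde{\mathfrak m}$. By Lemma 3.4,
$$\mathbb E\Big[\tilde v\int\pi\,d\mathfrak m\Big]\le C\,\mathbb E\Big[A\tilde v\int\pi\,d(\chi\circ Y)\Big].$$
The integral on the right is $O(\beta^{1-c_*})$ in $L^1$ by Proposition 3.5, and $O(\beta^3)$ in $L^2$ by (3.2). Interpolation bounds the right side by $C\beta^{1-c_*/2}$. At $t=0$ we have $Y=\iota$ and the bound is trivial. The term with $\tilde{\mathfrak m}$ is symmetric.

Finally, $|S|\le C_0v\tilde v$ with $C_0$ independent of $L$. Summing over $t$ and letting $r\to0$, we find
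$$|\Phi(1)-\Phi(0)|\le C\beta^{-c}+C_0\sup_{s,t\in[0,1]}\mathbb E\int_{|x|\ge L}\pi,\tag{3.6}$$
where the last density is constructed from $h_s+g_t$.

**Step 4: removing the cutoffs.** Compare $h_s$ with the solution of drift $0$, and $g_t$ with the solutions of drift $0$ and $\pm1$. These have Brownian increments, and Lemma 3.1 controls their values and maximizers. So there is a variable $Z$, with mean bounded uniformly in $s,t,L$, such that
$$h_s(x)+g_t(x)\le Z(1+|x|^{3/5})-\min(|x|,L^{3/4}),\qquad\int_{-1}^1\varrho*(h_s+g_t)\ge-Z.$$
On the event $Z\le L^{1/10}$, the mass of $\pi$ outside $[-L,L]$ tends to zero as $L\to\infty$, uniformly in $\beta$. Hence the last term in (3.6) does too.

Let $\beta\to\infty$ in (3.6), so that $U(X)$ tends to $\sup(X-V)$. Then let $L\to\infty$. The displayed bounds justify dominated convergence, and $\Phi(1)$ and $\Phi(0)$ tend to the two sides of the claimed identity. ∎

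### 3.5 From means to laws

*Proof of Theorem 1.2.* The "if" direction is Proposition 5.1, since the affine change preserves (S). We prove the other direction.

Let $\mathcal C$ be the Banach space of continuous functions $b$ with $b(0)=0$ and $b(x)=o(|x|^{3/5})$, with norm $\sup|b(x)|/(1+|x|^{3/5})$. Wiener measure has full support in $\mathcal C$. For $b,\tilde b\in\mathcal C$ consider
$$\mathbb E\big[b\diamond\mathcal M_{0,1}\diamond(\tilde b-\sqrt{1+\iota^2})\big].$$
The moment hypothesis and stationarity give $\mathcal M_{0,1}(y,x)\le Z(1+|x|^{3/5})-|y-x|$, where $Z$ has all moments. So this function of $(b,\tilde b)$ is convex and polynomially bounded, and hence continuous. The same is true with $\mathcal L$ in place of $\mathcal M$.

By Proposition 3.6, the difference of the two functions is orthogonal to every product of Cameron–Martin exponentials with smooth, compactly supported exponents. These products are total in $L^2$. The difference therefore vanishes almost everywhere, and by continuity everywhere.

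Let the terminal function decrease to a finitely supported one. For all $b\in\mathcal C$ and all $x_i,c_i$ we obtain
$$\mathbb E\max_i\big(b\diamond\mathcal M_{0,1}(x_i)+c_i\big)=\mathbb E\max_i\big(b\diamond\mathcal L_{0,1}(x_i)+c_i\big).$$
The right derivative in $c_1$ is the joint distribution function of the differences from the value at $x_1$. Hence the increments of $b\diamond\mathcal M_{0,1}$ and of $b\diamond\mathcal L_{0,1}$ have the same law.

It remains to recover the height at $0$. For either flow, with $h=B\diamond\mathcal M_{0,1}$ or $h=B\diamond\mathcal L_{0,1}$, the ergodic theorem and $\phi(0)=0$ give
$$h(0)=\lim_{L\to\infty}\frac1L\int_0^L\big(h(0)-h(x)+B(x)\big)dx.$$
So $h(0)$ is the same function of $B$ and the increments of $h$ in both cases. It follows that $b\diamond\mathcal M_{0,1}$ and $b\diamond\mathcal L_{0,1}$ have the same law for almost every $b$, and by continuity for every $b\in\mathcal C$.

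Adding constants and taking decreasing limits extends this to NW, and the same argument works at every time. The operators $f\mapsto f\diamond\mathcal M_{s,t}$ therefore satisfy Theorem 2.2, with monotonicity coming from metric composition. So $\mathcal M$ agrees with a directed landscape at rational points. By continuity it agrees everywhere. ∎

## 4. Shocks avoid maximizers: proof of Proposition 3.5

For small $\theta>0$ and a function $h$ with $h(0)=0$, define
$$G(h)=\mathbb P_g\big(h+g\le\theta\text{ on }[-1,1]\big),$$
where $g$ is a Brownian motion. This is a decreasing function of $h$. For Brownian $h$ its mean has order $\theta^2$ and its second moment has order $\theta^3$. Those two facts would allow the mean to come from values of order $\theta$. The next lemma shows that it comes from smaller values.

**Lemma 4.1.** *There is $c_0>0$ such that $G^*=G\,\mathbf 1(G>\theta^{1+c_0})$ satisfies $\mathbb EG^*(h)\le C\theta^{2+c_0}$ for Brownian $h$.*

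*Proof.* Put $N=\log(1/\theta)$ and
$$\Lambda(h)=\int_{\theta^2}^1h(x)\,x^{-3/2}dx.$$
For Brownian $h$ this is Gaussian with variance at most $CN$. Let $E$ be the event in the definition of $G$. For a small constant $\kappa>0$ let
$$T=\{|\Lambda(h-g)|\le\kappa N,\ \Lambda(h+g)\le-4\kappa N\}.$$
Write $G=G_1+G_2$, where $G_1=\mathbb P_g(E\cap T)$ and $G_2=\mathbb P_g(E\setminus T)$.

We first show that $\mathbb EG_2\le C\theta^{2+c}$. Since $h-g$ is independent of $E$, the first condition in $T$ fails on $E$ with probability at most $C\theta^2e^{-cN}$.

For the second condition, the constraint on $[-1,0]$ contributes an independent factor $C\theta$. On $[0,1]$, the law of $\theta-(h+g)$, restricted to positive paths, is that of a three-dimensional Bessel process $P$ started at $\theta$, weighted by $\theta/P(1)$. Realize $P$ as the norm of a three-dimensional Brownian motion. Then $\mathbb EP(1)^{-2}\le C$, and $P\ge|W|$ for a coordinate $W$ started at $0$. Thus $\Lambda(h+g)\le2-\Lambda(|W|)$.

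The variable $\Lambda(|W|)$ has mean $c_1N$ for some $c_1>0$, and it is $C\sqrt N$-Lipschitz in the Cameron–Martin norm. Take $\kappa=c_1/10$. Gaussian concentration and the Cauchy–Schwarz inequality give the required bound $C\theta^2e^{-cN}$.

We next show that $\mathbb EG_1^2\le C\theta^{3+c}$. Take independent copies $g_1,g_2$ of $g$, with corresponding events $E_i$ and $T_i$. On each side of the origin, $E_1\cap E_2$ confines a planar Brownian motion to a wedge of angle $2\pi/3$, starting at distance of order $\theta$ from the tip. By [Spi] this has probability $O(\theta^{3/2})$. Hence $\mathbb P(E_1\cap E_2)\le C\theta^3$.

On $T_1\cap T_2$,
$$\Lambda(h-g_1-g_2)=\Lambda(h-g_1)-\tfrac12\Lambda(h+g_2)+\tfrac12\Lambda(h-g_2)\ge\kappa N/2.$$
But $h-g_1-g_2$ is independent of the pair $(h+g_1,h+g_2)$, and so of $E_1\cap E_2$. This gives an extra factor $e^{-cN}$.

Finally, $G\,\mathbf 1(G>s)\le2G_2+4G_1^2/s$ for every $s>0$. Take $s=\theta^{1+c_0}$ with $c_0=c/2$. ∎

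*Proof of Proposition 3.5.* Fix $\epsilon>0$ much smaller than $c_0$, and put $\theta=\beta^{-1+\epsilon}$. Call a quantity *negligible* if it is $O(\beta^{-k})$ for every $k$, uniformly in $t$. Cover $[-\beta^\epsilon,\beta^\epsilon]$ by intervals $I=[z,z')$ of length $\theta^{2+\epsilon}$. There are at most $C\theta^{-2-3\epsilon}$ of them. Put
$$\Delta_I=\chi(Y_{z'})-\chi(Y_z),\qquad G_z=G(h(z+\cdot)-h(z)),$$
and define $G_z^*$ in the same way.

**Step 1: reduction to $G$.** By (3.2), the region $|x|>\beta^\epsilon$ contributes negligibly. The Brownian modulus of continuity gives the following outside an event of negligible probability. We have $\pi\le\beta^{2+\epsilon}$, and the oscillations of $h$ and $g$ on each $I$ are at most $\theta/10$. Also, $X-V$ varies by at most $\theta/10$ over distances $\beta^{-2}$.

If $X-V$ exceeds its value at $z$ by $\theta$ somewhere in $[z-1,z+1]$, then $\pi\le\beta^2e^{-\beta\theta/2}$ on $I$, which is negligible. Since $|V'|\le1$, the Cameron–Martin formula removes $V$ from $g$ on that interval at the cost of a factor $\beta^\epsilon$ and a negligible error. So, up to negligible errors,
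$$\mathbb E\int\pi\,d(\chi\circ Y)\le\beta^{2+2\epsilon}\sum_I\mathbb E[\Delta_IG_z]\le\beta^{2+2\epsilon}\Big(C\theta^{1+c_0}+\sum_I\mathbb E[\Delta_IG^*_z]\Big).\tag{4.1}$$
The second inequality uses $\sum_I\Delta_I\le C$.

**Step 2: moving a shock.** For a dyadic interval $J$, let $J^-$ be the dyadic interval of the same length immediately to its left. Define
$$F_{I,J}=\{Y_z\in J^-,\ Y_{z'}>\sup J,\ |h(z')-h(z)|\le\theta\}.$$
If $\Delta_I>\beta^{-10}$, choose $J$ with $\Delta_I/8<|J|\le\Delta_I/4$ and $Y_z\in J^-$. Then $Y_{z'}>\sup J$. Outside a negligible event we also have $|Y_z|\le\beta$, by Lemma 3.1. Hence
$$\Delta_I\le\beta^{-10}+8\sum_J|J|\,\mathbf 1(F_{I,J}),$$
where the sum runs over polynomially many intervals $J$, all of bounded length.

Fix $I$ and $J$. Let $\chi_J$ equal $0$ to the left of $J$ and $1$ to its right, and be linear on $J$. For $0\le u\le|J|^{1/2}$, mark with a superscript $u$ the objects built from the initial profile $B+u\chi_J$. The Cameron–Martin factor for this shift is at most $\beta^\epsilon$ outside a negligible event. Averaging over $u$ gives, up to a negligible error,
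$$\mathbb E[G_z^*\mathbf 1(F_{I,J})]\le\beta^\epsilon|J|^{-1/2}\,\mathbb E\int_0^{|J|^{1/2}}G_z^{*,u}\,\mathbf 1(F^u_{I,J})\,du.\tag{4.2}$$

We make two deterministic observations.

First, suppose that $F^u_{I,J}$ holds. The maximizer for $z$ lies to the left of $J$, where the profile was not raised. So it is also the leftmost maximizer when $u=0$, and $h^u(z)=h^0(z)$. Since $h^u\ge h^0$ everywhere and $G^*$ is decreasing,
$$G_z^{*,u}\le G_z^{*,0}\qquad\text{and}\qquad Y^0_z\in J^-.$$

Second, suppose that the event holds for two values $u<u'$. Then $h^{u'}(z)=h^u(z)$. Also $h^{u'}(z')\ge h^u(z')+u'-u$, because the maximizer for $z'$ lies to the right of $J$. The last condition in $F_{I,J}$ now gives $u'-u\le2\theta$.

The right side of (4.2) is therefore at most
$$2\theta\beta^\epsilon|J|^{-1/2}\,\mathbb E\big[G^*_z\,\mathbf 1(Y_z\in J^-)\big].$$
Multiply by $|J|$ and sum over $J$. For each length the events $\{Y_z\in J^-\}$ are disjoint, and the square roots of the lengths are summable. Since $h$ has Brownian increments, Lemma 4.1 gives
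$$\mathbb E[\Delta_IG_z^*]\le C\theta\beta^\epsilon\,\theta^{2+c_0}.$$
Summing over $I$ gives $C\theta^{1+c_0-5\epsilon}$. For small $\epsilon$, the right side of (4.1) is then at most $C\beta^{1-c_0/2}$. ∎

## 5. The identity for the directed landscape

The computation here is in the spirit of [GQ], and uses the model of [OY].

**Proposition 5.1.** *The directed landscape satisfies* (S).

*Proof.* **Step 1: positive temperature.** Fix $b,\beta>0$ and independent Brownian motions $\omega_0,\dots,\omega_n$. Put $h_0=\omega_0+b\iota$ and
$$h_j(x)=\omega_j(x)+\frac1\beta\log\int_{-\infty}^xe^{\beta(h_{j-1}-\omega_j)}.$$
For a functional $F$, let the measure $d_jF$ be its derivative with respect to the values of $\omega_j$. Define
$$\{F,F'\}=\sum_{j=0}^n\iint\operatorname{sgn}(y'-y)\,d_jF(y)\,d_jF'(y').$$
We claim that, for a test variable $\Xi$ of $(h_0,h_n)$,
$$\mathbb E\Big[\Xi\int\psi\,d(h_n-b\iota)\Big]=\mathbb E\int\psi(x)\,\{h_n(x),\Xi\}\,dx.\tag{5.1}$$

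Mollify every $\omega_j$, and write $F=h_n(x)$. Translation covariance gives
$$\partial_xh_n(x)=b+\sum_j\int\omega_j'\,d_jF.$$
The covariance of $\omega_j'(y)$ and $\omega_j(y')$ is a mollification of $\operatorname{sgn}(y'-y)$, plus a function of $y$ alone. Now integrate by parts in each $\omega_j$.

The function of $y$ contributes nothing, because adding a constant to $\omega_j$ changes neither $\Xi$ nor $d_jF$. The term containing the second derivative of $F$ also vanishes, because that derivative is symmetric and the kernel is odd. The remaining term is the mollified bracket.

All the derivative measures have bounded total variation. For almost every $x$, the measures $d_jF$ and $d_j\Xi$ have no common atom. Removing the mollification therefore gives (5.1).

We now compute the bracket. Let $\rho_x$ be the probability measure on $(-\infty,x)$ proportional to $e^{\beta(h_{j-1}-\omega_j)}$. The derivative of $h_j(x)$ is $\rho_x$ with respect to $h_{j-1}$, and $\delta_x-\rho_x$ with respect to $\omega_j$.

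We show by induction that $\{h_j(x),h_j(x')\}=1$ for $x<x'$. This is clear for $j=0$. Put $m=\rho_{x'}((-\infty,x))$. The restriction of $\rho_{x'}$ to $(-\infty,x)$ is $m\rho_x$. So the integrals of $\operatorname{sgn}(y'-y)$ against
$$\rho_x\otimes\rho_{x'},\qquad\delta_x\otimes\delta_{x'},\qquad\delta_x\otimes\rho_{x'},\qquad\rho_x\otimes\delta_{x'}$$
are $1-m$, $1$, $1-2m$ and $1$, respectively. The chain rule and the induction hypothesis give
$$\{h_j(x),h_j(x')\}=(1-m)+\big[1-(1-2m)-1+(1-m)\big]=1.$$

Also, $\{h_n(x),h_0(y)\}$ is the polymer average of $\operatorname{sgn}(y-Y_x)$, where $Y_x$ is the starting point of the polymer. Since the partial derivatives of $\xi$ sum to zero, (5.1) is exactly (S) for this model.

Let $\beta\to\infty$. The geodesic is almost surely unique, and $\mathbb P(Y_x=y_i)=0$ for almost every $x$. So (S) holds for Brownian last passage percolation. In particular, every $h_j$ has the increments of a Brownian motion with drift $b$.

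**Step 2: the scaling limit.** Take $b=2n^{1/3}+a$ and $\omega_0=B$, and set
$$H_n(x)=h_n(x+n^{1/3}/2)-2n^{2/3}-2n^{1/3}x,\qquad H=(B+a\iota)\diamond\mathcal L_{0,1}.$$
Then $H_n$ is the composition of $B+a\iota$ with the kernel in Theorem 2.1, and it satisfies (S) with drift $a$. Restricting the supremum to large compact sets shows that $\mathbb E(H(x)-H_n(x))_+\to0$.

At zero temperature, $h_j(x)-h_{j-1}(x)$ is the supremum of a Brownian motion with diffusivity $4$ and drift $-b$. Its mean is $2/b$. Therefore
$$\mathbb EH_n(x)=b(x+n^{1/3}/2)+2n/b-2n^{2/3}-2n^{1/3}x\longrightarrow ax+a^2/4.$$
By (2.1) the limit is $\mathbb EH(x)$. So $H_n(x)\to H(x)$ in $L^1$, for every $x$ and $a$.

These variables are convex in $a$, and their derivatives in $a$ are the maximizers. The limiting maximizer is unique, so the maximizers converge in probability. Thus (S) passes to the limit at $t=1$. Scaling gives it for every $t>0$. ∎
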